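\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\NA}{\overline{\operatorname{NA}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Supp}{Supp}

\subjclass[2020]{14E30, 32J27, 37F75}
\title{MMP for tensor structures on K\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the cone, base point free and flip theorems, and termination with
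scaling after adding a K\"ahler class, for an arbitrary log canonical twisted
tensor field on a klt compact K\"ahler variety of any dimension. Webs,
conformal structures and foliations are special cases. These results follow
from a sharp multiplier ideal version of the positivity theorem of Campana
and P\u aun.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Minimal Model Program for foliations was first developed on surfaces and
threefolds (e.g.\ see \cite{McQ08,Spi20,CS21}). In higher dimension, Cascini
and Spicer \cite{CS23}, building on \cite{ACSS}, reduced the program for
algebraically integrable foliations to termination of klt flips. They also
conjectured that it can be run without algebraic integrability when the
canonical class is not pseudo-effective \cite[Conjecture 4.3]{CS23}.
Contractions and flips were later constructed unconditionally in the
algebraically integrable case \cite{CHLX,LMX,CHL+}, and the program was run for
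smooth co-rank one foliations in \cite{CS26}. These arguments rely on the
leaves, or on first integrals, to find a classical pair with the same negative
extremal ray as the foliation.

\medskip

We show that such a pair exists for a much more general reason. It is enough to
have a line subsheaf of a tensor power of the tangent sheaf. There need be no
leaves, no underlying distribution and no ample divisor.

A {\bf tensor structure} $\F$ on a normal variety $X$ is a saturated rank one
subsheaf
\[
\mathcal L_\F\subset
\bigl(\wedge^{r_1}T_X\otimes\dots\otimes\wedge^{r_d}T_X\bigr)^{**},
\]
and its canonical class is $K_\F\coloneqq-\frac1d c_1(\mathcal L_\F)$.
Foliations, distributions and Poisson structures give examples with $d=1$. A
meromorphic conformal structure gives one with $d=2$, and a $d$-web of any rank
gives one with $d$ factors. Log discrepancies $A_{\F,\Delta}$ are defined as for
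foliations (cf.\ \S\ref{s_tensor}), and $A_X$ denotes the usual log discrepancy.

\begin{theorem}\label{t_main}
Let $X$ be a strongly $\mathbb Q$-factorial klt compact K\"ahler variety of
dimension $n$, let $\F$ be a tensor structure on $X$ and let $\Delta\ge0$ be a
$\mathbb Q$-divisor. Let $0<s\le1$ satisfy $(1-s)A_X+sA_{\F,\Delta}\ge0$, and set
\[
K_s\coloneqq(1-s)K_X+s(K_\F+\Delta).
\]
Then the following hold for every K\"ahler class $\omega$.
\begin{enumerate}
\item There are countably many rational curves $C_i$ with
$0<-K_s\cdot C_i\le2n$ such that
$\NA(X)=\NA(X)_{K_s\ge0}+\sum\mathbb R_+[C_i]$. Only finitely many of them are
$(K_s+\omega)$-negative.
\item If $K_s+\omega$ is nef, then it is semi-ample.
\item The contraction of any $K_s$-negative extremal ray exists and, if it is
small, so does its flip. Divisorial contractions and flips preserve the
hypotheses on $X$, $\F$ and $\Delta$.
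\item There is a finite sequence of steps $X\dashrightarrow X'$ of a $K_s$-MMP
with scaling of $\omega$ such that either $K'_s+\omega'$ is semi-ample, or $X'$
admits a Mori fibre space for both $K'_s$ and $K'_s+\omega'$.
\end{enumerate}
In particular, if $K_s$ is not pseudo-effective, then some $K_s$-MMP ends with a
Mori fibre space.
\end{theorem}

For $s=1$ the hypothesis says that $(\F,\Delta)$ is log canonical, so the
Theorem contains the $\mathbb Q$-factorial case of \cite[Conjecture 4.3]{CS23}.
We do not prove termination when $K_s$ is pseudo-effective and no K\"ahler class
is added (cf.\ Section \ref{s_open}).

\medskip

Campana and P\u aun \cite{CP19} proved that, on a projective manifold with $K_X$
pseudo-effective, every quotient of a tensor power of $\Omega^1_X$ has
pseudo-effective determinant. The heart of this paper is a version of their
theorem which also controls singularities. We denote by $\sigma_E$ the minimal
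multiplicity of a class along a prime divisor $E$ over $X$.

\begin{theorem}\label{t_comp}
Let $X$ be a klt compact K\"ahler variety, let $\F$ be a tensor structure on $X$
and let $\Delta\ge0$ be a $\mathbb Q$-divisor such that $K_\F+\Delta$ is
$\mathbb Q$-Cartier. Let $t>0$ satisfy $A_X+tA_{\F,\Delta}\ge\varepsilon_0A_X$
for some $\varepsilon_0>0$. Let $\omega$ be a K\"ahler class, let
$0\le\kappa<1/t$ and set
\[
Q\coloneqq t(K_\F+\Delta)+\omega,\qquad\Gamma\coloneqq K_X+Q+\kappa\omega.
\]

If $\Gamma$ is big, then $Q$ is big and there exists $c<1$ such that
\[
\sigma_E(Q)\le cA_X(E)+\sigma_E(\Gamma)
\]
for every prime divisor $E$ over $X$.
\end{theorem}

Thus, when $\Gamma$ is K\"ahler, $Q$ is the boundary of a generalised klt pair.
Theorem \ref{t_main} then follows from the K\"ahler MMP of Hacon and Xie
\cite{HX26}. Here are two further consequences.

\begin{corollary}\label{c_proj}
Let $X$ be a klt projective variety.
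\begin{enumerate}
\item Let $\F,\Delta,t,\kappa$ be as in Theorem \ref{t_comp}, let $H$ be an
ample $\mathbb R$-divisor and let $M\equiv K_X+t(K_\F+\Delta)+H$ be a Cartier
divisor. If $M+\kappa H$ is nef, then $H^i(X,\mathcal O_X(M))=0$ for all $i>0$.
\item $X$ is of Fano type if and only if it carries a tensor structure $\F$ and a
$\mathbb Q$-divisor $\Delta\ge0$ such that $(\F,\Delta)$ is log canonical and
$-(K_\F+\Delta)$ is ample.
\end{enumerate}
\end{corollary}

The bound $\kappa<1/t$ is optimal in (1), as one sees by taking $X=\mathbb P^1$,
$\mathcal L_\F=T_X$, $\Delta=0$ and $M=K_X$.

\subsection{Sketch of the proof}
Consider a $(K_\F+\Delta)$-negative ray of flipping type on which $K_X$ is
positive. If the flip $X^+$ existed and were not klt, then generic
semi-positivity on a non-klt place $E$ of $X^+$ would force the tensor to have
non-positive log discrepancy along $E$. This is impossible after a flip. The
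difficulty is that we cannot construct $X^+$ until we know that it is klt.

We therefore argue on approximations of the missing model. By continuity, we
reduce to the borderline case $c=1$ of Theorem \ref{t_comp}. We first choose a
Fujita approximation $Q=P+N$ such that all the divisors which $X^+$ should
contract have small degree with respect to $P$ (Lemma \ref{l_approx}). This uses
Tosatti's Morse inequality \cite{Tos26}. We then solve a Monge--Amp\`ere
equation in the class $P$ which concentrates a fixed small amount of mass along
$E$. The Bochner formula shows that the same degree is bounded from below by a
constant (Proposition \ref{p_key}), and this is a contradiction.

Proving semi-positivity by the Bochner formula on a resolution goes back to
Enoki \cite{Eno88} and Guenancia \cite{Gue16}. Mass concentration is due to
Demailly \cite{Dem93}, and our second, auxiliary equation is in the spirit of
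\cite{GPT23}.

\section{Preliminaries}

\subsection{Notations and preliminary results}
Varieties are normal irreducible complex spaces, and resolutions are projective.
A {\bf class} is an element of $H^{1,1}_{\rm BC}(X)$. We often omit pull-backs of
classes from the notation. A class is {\bf semi-ample} if it is the pull-back of
a K\"ahler class by a contraction. A variety is {\bf strongly
$\mathbb Q$-factorial} if every reflexive sheaf of rank one has an invertible
reflexive power. On a klt compact K\"ahler variety, a class is K\"ahler if and
only if it is positive on $\NA(X)\setminus\{0\}$ (cf.\ \cite[\S2]{HX26}). We
write $B^+$ for the positive part of a divisor $B$, and we normalise $dd^c$ so
that $dd^c\log|f|^2=[\operatorname{div}f]$.

Let $X$ be a klt compact K\"ahler variety. For a fixed resolution $Y_0\to X$ and
a fixed divisor $D\ge0$ on $Y_0$, there exists $C>0$ such that
\begin{equation}\label{e_A}
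A_{Y_0}(E)+\ord_ED\le CA_X(E)\qquad\text{for every $E$ over $X$.}
\end{equation}
If $\alpha$ is big, then $\sigma_E(\alpha)$ is the generic Lelong number along
$E$ of a current with minimal singularities in $\alpha$. If $\alpha$ is
pseudo-effective, it is the limit of $\sigma_E(\alpha+x\omega)$ as $x\to0^+$,
where $\omega$ is K\"ahler \cite{Bou04}. The functions $\sigma_E/A_X(E)$ are
non-negative and convex on the big cone. By \eqref{e_A} they are locally bounded,
uniformly in $E$. Hence they are locally Lipschitz, uniformly in $E$.

\begin{theorem}[\cite{Tos26}]\label{t_morse}
If $\alpha$ and $\beta$ are nef classes on a compact K\"ahler manifold of
dimension $n$, then $\vol(\alpha-\beta)\ge\alpha^n-n\alpha^{n-1}\cdot\beta$. In
particular, $\alpha-\beta$ is big if the right hand side is positive.
\end{theorem}

We call a class $\gamma$ on $X$ {\bf klt adjoint} if there is a resolution
$\pi\colon Y\to X$ such that
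\[
\pi^*\gamma=K_Y+B+P,
\]
where $P$ is a nef and big class, $B$ is an $\mathbb R$-divisor with simple
normal crossing support and coefficients $<1$, and $\pi_*B\ge0$. Such a class is
the canonical class of a generalised klt pair with modified big boundary.

\begin{theorem}[{\cite[Theorems 1.2--1.5 and \S4]{HX26}}]\label{t_HX}
Let $\gamma$ be a klt adjoint class on a strongly $\mathbb Q$-factorial compact
K\"ahler variety $X$ of dimension $n$.
\begin{enumerate}
\item Every $\gamma$-negative extremal ray of $\NA(X)$ is spanned by a rational
curve $C$ with $-\gamma\cdot C\le2n$.
\item If $\gamma$ is nef, then it is semi-ample.
\item Every $\gamma$-negative extremal ray has a projective contraction
$f\colon X\to Z$, with $f^*H^{1,1}_{\rm BC}(Z)$ of codimension one, and a flip if
$f$ is small. The result of a divisorial contraction or flip is a strongly
$\mathbb Q$-factorial klt compact K\"ahler variety.
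\item If $\omega$ is a modified K\"ahler class and $\gamma+\omega$ is nef, then
we may run a $\gamma$-MMP with scaling of $\omega$ which ends either with a model
on which $\gamma$ is semi-ample or with a Mori fibre space.
\end{enumerate}
\end{theorem}

\subsection{Tensor structures}\label{s_tensor}
Let $\F$ be a tensor structure with $d$ factors and let $\pi\colon Y\to X$ be a
resolution. Saturating, we get a tensor structure $\F_Y$ on $Y$. Its sheaf
$\mathcal L_{\F_Y}$ is a line bundle, and the inclusion is a section
\[
v\in H^0\Bigl(Y,\bigotimes_k\wedge^{r_k}T_Y\otimes\mathcal L_{\F_Y}^{-1}\Bigr)
\]
which does not vanish along any divisor. Let $E\subset Y$ be a prime divisor.
At a general point of $E$, we may view $v$ as a meromorphic section of
$\bigotimes_k\wedge^{r_k}T_Y(-\log E)\otimes\mathcal L_{\F_Y}^{-1}$. We define
$\epsilon(E)\in[0,1]$ by letting $d\,\epsilon(E)$ be the order of its pole. For a
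foliation, $\epsilon(E)$ is $0$ if $E$ is invariant and $1$ otherwise.

Let $\Delta\ge0$ be such that $K_\F+\Delta$ is $\mathbb Q$-Cartier. We write
\[
K_{\F_Y}=\pi^*(K_\F+\Delta)+\sum a(E)E,\qquad\pi_*\sum a(E)E=-\Delta,
\]
and we set $A_{\F,\Delta}(E)\coloneqq a(E)+\epsilon(E)$. This does not depend on
$Y$. The pair $(\F,\Delta)$ is {\bf log canonical} if $A_{\F,\Delta}\ge0$.

On a manifold of dimension $n$ we have
$\wedge^rT\simeq\Omega^{n-r}\otimes K^{-1}$, and forms pull back to forms. Thus,
for a modification $\rho\colon Y\to Y_0$ of manifolds,
\begin{equation}\label{e_pull}
K_{\F_Y}-\rho^*K_{\F_{Y_0}}\le K_{Y/Y_0}.
\end{equation}

\subsection{Fujita approximations}
Approximations for which $K_{Y/Y_0}\cdot P^{n-1}$ is small were constructed by
Trusiani \cite{Tru26}. We need to control the multiplicities of the fixed part at
the same time, so we give a complete proof. Step 2 follows an idea of
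\cite{BD12}, and Step 4 is the orthogonality argument of \cite{BDPP}.

\begin{lemma}\label{l_approx}
Let $Q$ be a big class on a klt compact K\"ahler variety $X$ of dimension $n$.
Then there are a resolution $Y_0\to X$ and an $\mathbb R$-divisor $D\ge0$ on
$Y_0$, whose support contains every exceptional divisor, with the following
property. For each $\delta>0$ there are a modification $\rho\colon Y\to Y_0$ with
$Y$ smooth, a K\"ahler class $P$ and an $\mathbb R$-divisor $N\ge0$ on $Y$ such
that $Q=P+N$ and
\begin{enumerate}
\item $|\ord_EN-\sigma_E(Q)|\le\delta A_X(E)$ for every $E$ over $X$; and
\item $(N+\rho^*D+K_{Y/Y_0})\cdot P^{n-1}\le\delta P^n$.
\end{enumerate}
Moreover, such a decomposition exists on every sufficiently high $Y$, with $N$
supported on the union of $\rho^*D$ and the $\rho$-exceptional divisors.
\end{lemma}

\begin{proof}
\emph{Step 1.} On a resolution of $X$, choose a K\"ahler current in $Q$ with
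analytic singularities along the non-K\"ahler locus \cite[Theorem 3.17]{Bou04}.
Resolving its singularities, we obtain $Y_0$ and a decomposition
$Q=[\omega_0]+D$, where $\omega_0$ is a K\"ahler form and each component of
$D\ge0$ either is exceptional over $X$ or lies in the non-K\"ahler locus.

Every K\"ahler current in $Q$ has positive generic Lelong number along each
exceptional divisor. Otherwise, after regularising, it would restrict to a
K\"ahler current on a contracted curve, on which $Q$ has degree zero. Hence
$\Supp D$ contains these divisors, and every K\"ahler current in $Q$ is singular
along every component of $D$.

We claim that every closed positive current $T$ in $Q+D$ satisfies $T\ge[D]$. If
not, consider the currents $x(T-[D])+(1-x)(\omega_0+[D])$ in $Q$. There is a
first $x\in(0,1)$ for which the coefficient of some component of $D$ vanishes.
For this $x$ we get a K\"ahler current which is not singular along that
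component, a contradiction. Thus,
\begin{equation}\label{e_vol}
\vol(Q+D)=\vol(Q).
\end{equation}

\emph{Step 2.} Let $\theta_0$ be a smooth form in $Q$ and let $V$ be the largest
non-positive $\theta_0$-psh function. Choose $\psi_0\le-1$ with
$\theta_0+dd^c\psi_0=\omega_0+[D]$. Cover $Y_0$ by finitely many charts
$U_j'\Subset U_j$, whose coordinates extend beyond $\overline{U_j}$ and on which
$\theta_0=dd^ch_j$. We claim that there exists $C$ such that, for all $m\gg0$ and
all $x\in U'_j\setminus\Supp D$, there is a radius $r<1/m$ with
\begin{equation}\label{e_ball}
mr\ge e^{C\psi_0(x)}\qquad\text{and}\qquad
\sup_{B_j(x,r)}mV\le mV(x)-C\psi_0(x).
\end{equation}
Set
\[
V_j(x)\coloneqq\inf_{0<r<1/m}\Bigl(\sup_{B_j(x,r)}(V+h_j)-\frac1m\log(mr)\Bigr)
-h_j(x).
\]
By Kiselman's minimum principle, $V_j$ is $\theta_0$-psh. Clearly
$V_j\le O(1/m)$. Since balls in different charts are comparable, we have
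$V_j\le V_k+O(1/m)$ on $U_j\cap U_k$. Let $\chi_j\le0$ be smooth, equal to $0$ on
$U'_j$ and to $-1$ near $\partial U_j$. For a large constant $C_0$, the function
$V'\coloneqq\max_j(V_j+C_0\chi_j/m)$ is then quasi-psh on $Y_0$, and
$\theta_0+dd^cV'\ge-C_1\omega_0/m$ with $C_1$ independent of $m$.

The function $(V'+C_1\psi_0/m)/(1+C_1/m)$ is $\theta_0$-psh and at most $O(1/m)$,
so it is at most $V+O(1/m)$. Hence $V_j\le V-C_2\psi_0/m$ on $U'_j$. Thus, for
some $r<1/m$,
\[
\Bigl(\sup_{B_j(x,r)}mV-mV(x)\Bigr)+\log\frac1{mr}\le-C\psi_0(x).
\]
Both terms on the left are non-negative, and \eqref{e_ball} follows.

\smallskip
\emph{Step 3.} Let $\mathfrak a$ be the ideal of functions $f$ such that
$|f|^2e^{-mV}$ is locally integrable. For such an $f$, the mean value and Cauchy
inequalities on the balls \eqref{e_ball} give
$|f|^2+|df|^2\le C_{f,m}\,e^{mV-C_3\psi_0}$, where $C_3$ does not depend on $m$.
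Thus, for every $E$ and all local coordinates $x_i$,
\begin{equation}\label{e_ord}
\min\{\ord_Ef,\ \ord_E(\partial f/\partial x_i)\}\ge m\sigma_E(Q)-C_3\ord_ED.
\end{equation}
On the other hand, $\ord_E\mathfrak a\le m\sigma_E(Q)$ by the Ohsawa--Takegoshi
theorem.

Let $Y'\to Y_0$ be the normalised blow-up of $\mathfrak a$ and let $E\subset Y'$
be an exceptional divisor. We claim that
\begin{equation}\label{e_rees}
A_{Y_0}(E)\le nC_3\ord_ED.
\end{equation}
Let $f_0,\dots,f_l$ be local generators of $\mathfrak a$ with
$\ord_Ef_0=\ord_E\mathfrak a>0$. Among the functions $f_k/f_0$ and $x_i$ we may
find $y_1,\dots,y_{n-1}$ which restrict to coordinates at a general point of
$E$. Then
\[
\frac{df_0}{f_0}\wedge dy_1\wedge\dots\wedge dy_{n-1}
=J\,dx_1\wedge\dots\wedge dx_n
\]
has a simple pole along $E$, so $\ord_EJ=-A_{Y_0}(E)$. Now $J$ is a polynomial of
degree at most $n$ in the functions $f_0^{-1}\partial f_k/\partial x_i$, whose
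coefficients are regular along $E$. Hence one of these functions has order at
most $-A_{Y_0}(E)/n$. By \eqref{e_ord} its order is at least $-C_3\ord_ED$, and
\eqref{e_rees} follows.

\smallskip
\emph{Step 4.} Let $Y$ be any resolution of $Y'$ and write
$\mathfrak a\mathcal O_Y=\mathcal O_Y(-mN')$. Demailly's regularisation
\cite{Dem92} gives numbers $\varepsilon_m\to0^+$ and currents in $Q$, bounded
below by $-\varepsilon_m\omega_0$, with potentials
$\frac1m\log\sum|f_k|^2+O(1)$. Thus, if we set
\[
P\coloneqq\frac{Q+\varepsilon_m[\omega_0]-N'}{1+\varepsilon_m},\qquad
N\coloneqq\frac{N'+\varepsilon_m\rho^*D}{1+\varepsilon_m},
\]
then $P$ is nef and $Q=P+N$. By Step 3,
\[
\sigma_E(Q)-\tfrac{C_3}m\ord_ED\le\ord_EN'\le\sigma_E(Q)\le\ord_ED.
\]
Hence $N\le\rho^*D$ and, by \eqref{e_A}, (1) holds for $m\gg0$. Since $P$ is
pulled back from $Y'$, \eqref{e_rees} gives
$K_{Y/Y_0}\cdot P^{n-1}\le nC_3\,\rho^*D\cdot P^{n-1}$. Every positive current
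in $Q$ dominates $[N']$, so $(1+\varepsilon_m)^nP^n\ge\vol(Q)$. To get (2), it is
therefore enough to show that $\rho^*D\cdot P^{n-1}\to0$.

Write the class of $D$ as $\omega_1-\omega_2$, with $\omega_1,\omega_2$ K\"ahler
on $Y_0$. The mixed intersection numbers of $P,\omega_1,\omega_2$ are bounded
independently of $m$, because $Q-P$ is pseudo-effective. By \eqref{e_vol} and
Theorem \ref{t_morse}, for $0<x<1$ we have
\[
\vol(Q)\ge\vol(P+x\omega_1-x\omega_2)\ge P^n+nx\,\rho^*D\cdot P^{n-1}-Cx^2.
\]
Letting $m\to\infty$ and then $x\to0$ gives what we want.

Finally, fix $m$ such that (1) and (2) hold with $\delta/2$. Choose a
$\rho$-exceptional $F\ge0$ such that $[\omega_0]-F$ is K\"ahler on $Y$, and
replace $(P,N)$ by $(1-x)(P,N)+x([\omega_0]-F,\rho^*D+F)$ with $0<x\ll1$.
\end{proof}

\section{Positivity with multiplier ideals}

We start with the analytic estimate. The point of part (2) is that the constant
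does not depend on $Y$.

\begin{proposition}\label{p_key}
Let $Y$ be a compact K\"ahler manifold of dimension $n$ with a tensor structure
$\F$ and a simple normal crossing divisor $\sum E_j$. Let $\theta$ be a K\"ahler
form with class $P$ and let $\omega$ be a closed semi-positive $(1,1)$-form. Let
$t>0$ and $0\le\kappa\le1/t$. Let $B=\sum b_jE_j$ and $G=\sum g_jE_j$ be
$\mathbb R$-divisors with $b_j\le1$, such that
\[
K_\F=G+\frac1t(P-[\omega])\qquad\text{and}\qquad
K_Y+B+2P+\kappa[\omega]\ \text{ is nef.}
\]
Set $\Lambda\coloneqq(B^++G^+)\cdot P^{n-1}/P^n$ and $K\coloneqq4+1/t$.
\begin{enumerate}
\item We have $(1/t-\kappa)\,[\omega]\cdot P^{n-1}\le(K+\Lambda)P^n$.
\item Assume that $b_1=1$, and set $E\coloneqq E_1$ and
$q\coloneqq g_1+\epsilon(E)$. Let $\rho\colon Y\to Y_0$ be a modification of a
manifold with a volume form $\Omega_0$. Assume that $\alpha,\tau>0$ satisfy
\[
4\tau A_{Y_0}(E)\le\alpha q\qquad\text{and}\qquad
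\sup_\psi\int_Ye^{-\alpha\psi}\rho^*\Omega_0<\infty,
\]
where $\psi$ runs over the $\theta$-psh functions with $\sup\psi=0$. Then
$\Lambda\ge c(n,t,\tau)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the metrics.} Let $z_j$ be the section defining $E_j$. Fix a
metric on $\mathcal O_Y(E_j)$ with $|z_j|\le1$ and with curvature $\Theta_j$. For
$0<\varepsilon<1$, set
\[
\ell_j\coloneqq\log|z_j|^2,\qquad
\ell_{j,\varepsilon}\coloneqq\log(|z_j|^2+\varepsilon),\qquad
\zeta\coloneqq C_0\sum_j\frac{\varepsilon}{|z_j|^2+\varepsilon}.
\]
Since $\Theta_j+dd^c\ell_{j,\varepsilon}\ge
\frac{\varepsilon}{|z_j|^2+\varepsilon}\Theta_j$, we may fix $C_0$ so that
\[
R_j\coloneqq\Theta_j+dd^c\ell_{j,\varepsilon}+\zeta\theta\ge0.
\]
The class $K_Y+B+3P+\kappa[\omega]$ is K\"ahler, so there is a volume form
$\Omega$ with $\Ric\Omega\le\sum b_j\Theta_j+3\theta+\kappa\omega$. Fix
$a_0\in(0,1)$ such that $\sum a_j\Theta_j\le\theta$ whenever $0\le a_j\le a_0$.
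For $0<a\le a_0$, let $\nu_{a,\varepsilon}$ be the probability measure
proportional to
\[
\exp\Bigl(-(b_1-a)\ell_{1,\varepsilon}
-\sum_{j\ne1}(b_j-a_0)\ell_{j,\varepsilon}\Bigr)\Omega.
\]
For fixed $a$, its density is bounded in $L^p$ for some $p>1$, uniformly in
$\varepsilon$. Moreover,
\[
\Ric\nu_{a,\varepsilon}\le
S\coloneqq4\theta+\kappa\omega+\sum b_j^+R_j+C\zeta\theta.
\]
Here and below, $C$ denotes constants which do not depend on $a$ or
$\varepsilon$.

Fix $\delta\in(0,1/3)$. In case (2), we choose it depending only on $n,t,\tau$ so
that
\begin{equation}\label{e_delta}
\tau n(3\delta)^{-1/n}\ge(K+\tau)n+1.
\end{equation}
Let $\mu\coloneqq(1-\delta)\nu_{a_0,\varepsilon}+\delta\nu_{a,\varepsilon}$. The
function $\log(e^x+e^y)$ is convex and its partial derivatives are positive with
sum one, so we also have $\Ric\mu\le S$. By Yau's theorem, there is a K\"ahler
form
\[
\eta=\theta+dd^c\psi,\qquad\sup\psi=0,\qquad\eta^n=P^n\,\mu.
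\]
We write $\tr$ for the trace with respect to $\eta$, and
$\Box\coloneqq\tr dd^c$.

\smallskip
\emph{Step 2: the Bochner formula.} Choose a metric on $\mathcal L_\F^{-1}$ whose
curvature is $d$ times $\sum g_j\Theta_j+(\theta-\omega)/t$. Let $v$ be the
section defining $\F$ and set
\[
u\coloneqq\frac1d\log|v|^2_\eta-\sum g_j\ell_{j,\varepsilon}.
\]
The mean curvature of $(T_Y,\eta)$ is the Ricci endomorphism. Since
$\Ric\eta\le S$ and $S\ge0$, the mean curvature of each $\wedge^rT_Y$ is at most
$(\tr S)\operatorname{Id}$. Thus, in the sense of distributions,
\begin{equation}\label{e_bochner}
\Box u\ge(1/t-\kappa)\tr\omega-K\tr\theta-\mathcal E,
\end{equation}
where
$\mathcal E\coloneqq\tr\bigl(\sum(b_j^++g_j^+)R_j+C\zeta\theta\bigr)\ge0$.

For fixed $a$, the potentials $\psi$ are bounded uniformly in $\varepsilon$ by
\cite{Kol98}. By the Chern--Levine--Nirenberg inequality, so is
$\int|\ell_j|\,\theta\wedge\eta^{n-1}$. Since
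\[
\frac{\varepsilon}{|z_j|^2+\varepsilon}\le
\sqrt\varepsilon+\frac{2|\ell_j|}{|\log\varepsilon|},
\]
it follows that $\int\zeta\,\theta\wedge\eta^{n-1}\to0$. Hence, for fixed $a$,
\begin{equation}\label{e_error}
\lim_{\varepsilon\to0}\int_Y\mathcal E\,d\mu=n\Lambda.
\end{equation}
Integrating \eqref{e_bochner} against $\mu$, we obtain (1). From now on we are in
case (2).

\smallskip
\emph{Step 3: an upper bound for a superlevel set.} Let
$w_0\coloneqq u-(K+\tau)\psi$. Then
\[
w_0\le C+n\log(1+\tr_\theta\eta)+C\sum|\ell_j|+(K+\tau)|\psi|,
\]
and the right hand side is bounded in $L^1(\theta^n)$, uniformly in $a$ and
$\varepsilon$. Since the density of $\nu_{a_0,\varepsilon}$ is bounded in $L^p$,
there exists $k$, independent of $a$ and $\varepsilon$, such that
$\nu_{a_0,\varepsilon}\{w_0\ge k\}\le\delta$. Thus, the compact set
$\{w_0\ge k\}$ has $\mu$-measure at most $2\delta$.

Choose a smooth function $f>0$ with $\int f\,d\mu=1$ and $f\ge1/(3\delta)$ on
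this set. By Yau's theorem again, there is a K\"ahler form
\[
\eta_1=\theta+dd^c\psi_1,\qquad\sup\psi_1=0,\qquad\eta_1^n=f\eta^n.
\]
Let $w\coloneqq w_0+\tau\psi_1\le w_0$. On $\{w\ge k\}$ we have
$\tr\eta_1\ge nf^{1/n}\ge n(3\delta)^{-1/n}$. Hence, by \eqref{e_bochner} and
\eqref{e_delta}, on this set
\[
\Box w\ge\tau\tr\eta_1-(K+\tau)n-\mathcal E\ge1-\mathcal E.
\]
The function $w$ is smooth outside the zero set of $v$, along which it tends to
$-\infty$. If $k'\in(k,k+1)$ is a regular value, then Stokes' theorem gives
$\int_{\{w\ge k'\}}\Box w\,d\mu\le0$. Therefore,
\begin{equation}\label{e_level}
\delta\,\nu_{a,\varepsilon}\{w>k+1\}\le\mu\{w>k+1\}\le\int_Y\mathcal E\,d\mu.
\end{equation}

\smallskip
\emph{Step 4: a lower bound for the same set.} We claim that
\begin{equation}\label{e_claim}
\nu_{a,\varepsilon}\{w>k+1\}\ge1/10
\end{equation}
if $a$ is small and $\varepsilon$ is small in terms of $a$. Together with
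\eqref{e_error} and \eqref{e_level}, this gives $\Lambda\ge\delta/(10n)$ and
concludes the proof.

Set $T\coloneqq-\ell_1$, $A\coloneqq A_{Y_0}(E)$ and
$\theta_{\log}\coloneqq\theta+d\ell_1\wedge d^c\ell_1$. The last form is
comparable to a smooth metric on $T_Y(-\log E)$. There is a proper analytic
subset $\Sigma\subset E$, containing $E\cap E_j$ for all $j\ne1$, such that near
each point of $E\setminus\Sigma$ we have
\begin{equation}\label{e_local}
\frac1d\log|v|^2_{\theta_{\log}}=\epsilon(E)T+O(1),\qquad
\log\frac{\rho^*\Omega_0}{\theta^n}=-(A-1)T+O(1).
\end{equation}
Since $b_1=1$, the radial part of $\nu_{a,0}$ along $E$ is proportional to
$e^{-aT}dT$. Thus, as $a\to0$, the measures $\nu_{a,0}$ converge to an absolutely
continuous probability measure $\nu_E$ on $E$, and $aT$ becomes an independent
exponential variable. Choose an open set $U\subset Y$, whose closure is disjoint
from the other $E_j$ and on which \eqref{e_local} holds uniformly, such that
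$\nu_E(U\cap E)>9/10$. Let
\[
U_a\coloneqq U\cap\{1\le aT\le2\}.
\]
Since $\frac9{10}(e^{-1}-e^{-2})>\frac15$, we have
$\nu_{a,\varepsilon}(U_a)>1/5$ for $a$ small and $\varepsilon$ small in terms of
$a$. We also assume that $\varepsilon\le e^{-2/a}$, so that
$\varepsilon\le|z_1|^2$ on $U_a$. We now remove two subsets from $U_a$.

First, let $\gamma\coloneqq\min\{1,q/(4n)\}$ and
$\theta'\coloneqq\theta+c_0\,dd^ce^{\gamma\ell_{1,\varepsilon}}$. For a small
$c_0>0$, independent of $a$ and $\varepsilon$, we have $\theta'>0$ on $Y$ and
$\theta'\ge C^{-1}e^{-\gamma T}\theta_{\log}$ on $U_a$. Since
$\int\tr\theta'\,d\mu=n$, the set where $\tr\theta'>20n/\delta$ has
$\nu_{a,\varepsilon}$-measure at most $1/20$. On its complement in $U_a$ we have
$\eta\ge C^{-1}e^{-\gamma T}\theta_{\log}$, and \eqref{e_local} gives
\[
u\ge(g_1+\epsilon(E)-n\gamma)T-C\ge\tfrac34qT-C.
\]

Second, on $U_a$ we have
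$\nu_{a,\varepsilon}\le Ce^T\theta^n\le Ce^{AT}\rho^*\Omega_0$. Hence
\[
\nu_{a,\varepsilon}\bigl(U_a\cap\{\alpha\psi_1<-2AT\}\bigr)
\le C\int_{U_a}e^{-\alpha\psi_1-AT}\rho^*\Omega_0\le Ce^{-1/a},
\]
which is less than $1/20$ for $a$ small. On the complement of this set in $U_a$
we have $\tau\psi_1\ge-qT/2$.

What remains of $U_a$ has measure at least $1/10$, and on it
\[
w\ge u+\tau\psi_1\ge\frac{qT}4-C\ge\frac q{4a}-C.
\]
Since $k$ does not depend on $a$, this proves \eqref{e_claim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_comp}]
For $x\ge0$, let $Q_x$ and $\Gamma_x$ be the classes obtained by replacing
$\omega$ with $(1+x)\omega$. Each $\Gamma_x$ is big. On the half-line
$I\coloneqq\{x\ge0\mid Q_x\text{ is big}\}$, consider
\[
c(x)\coloneqq\sup_E\frac{\sigma_E(Q_x)-\sigma_E(\Gamma_x)}{A_X(E)}.
\]
This function is continuous, and it is non-positive for $x\gg0$ because $Q_x$ is
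then K\"ahler. We show that, for $x\in I$:
\begin{itemize}
\item[(a)] $c(x)\ne1$; and
\item[(b)] if $c(x)<1$, then $Q_x-\xi\omega$ is big, where
$\xi=\xi(n,t,\kappa)>0$.
\end{itemize}
By (a) we have $c<1$ on $I$, and then (b) implies that $0\in I$. This proves the
Theorem. To prove (a) and (b), we may rename $\omega$ and assume that $x=0$.

\medskip

Let $Y_0$ and $D$ be given by Lemma \ref{l_approx} for $Q$. Given $\delta>0$, we
apply the Lemma to both $Q$ and $\Gamma$ on a common resolution
$\rho\colon Y\to Y_0$, and we write
\[
Q=P+N,\qquad\Gamma=P'+N'.
\]
We may assume that a simple normal crossing divisor $\sum E_j$ contains $N$,
$N'$, the strict transform of $\Delta$ and every exceptional divisor over $X$.
Let
\[
G\coloneqq\frac1tN+\sum a(E_j)E_j,
\]
so that $K_{\F_Y}=G+(P-\omega)/t$. For $y\ge1/2$, let
\[
B_y\coloneqq\frac1y(N-N')-K_{Y/X}.
\]
Since $N-N'=P'-P-K_X-\kappa\omega$, we have
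\begin{equation}\label{e_By}
K_Y+B_y=\frac1y(P'-P-\kappa\omega)+\Bigl(1-\frac1y\Bigr)K_X.
\end{equation}
By \eqref{e_pull}, $B_y^++G^+\le C(N+\rho^*D+K_{Y/Y_0})$, where $C$ does not
depend on $\delta$ or $y$. Thus, the number $\Lambda$ of Proposition \ref{p_key}
satisfies
\begin{equation}\label{e_small}
\Lambda\le C\delta.
\end{equation}
Finally, let $c_\delta\coloneqq\sup_E\ord_E(N-N')/A_X(E)$. Then
$|c_\delta-c(0)|\le2\delta$. Moreover, $y\ge c_\delta$ if and only if $(Y,B_y)$
is sub-log canonical, that is, if and only if the coefficients of $B_y$ are at
most one.

\medskip

We prove (a). Assume that $c(0)=1$, let $\delta$ be small and take $y=c_\delta$.
Then the coefficients of $B_y$ are at most one, and some component $E$ has
coefficient one. By \eqref{e_By}, the class $K_Y+B_y+2P+\omega/t$ is equal to
\[
\Bigl(2-\frac1y\Bigr)P+\frac1yP'
+\Bigl[\Bigl(1-\frac1y\Bigr)K_X+\Bigl(\frac1t-\frac\kappa y\Bigr)\omega\Bigr].
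\]
It is nef, since $y$ is close to $1$ and $\kappa<1/t$. As
$\ord_EN\ge yA_X(E)$, we have
\[
q=\frac1t\ord_EN+A_{\F,\Delta}(E)\ge\frac{\varepsilon_0-2\delta}tA_X(E)
\ge c_1A_{Y_0}(E),
\]
where, by \eqref{e_A}, $c_1>0$ does not depend on $\delta$.

Let $\theta_0$ be a smooth form in $Q$ on $Y_0$ and let $\Omega_0$ be a volume
form. By the uniform version of Skoda's theorem \cite{Tia87}, there exists
$\alpha>0$, independent of $\delta$, such that
$\int e^{-\alpha\varphi}\Omega_0$ is uniformly bounded for $\theta_0$-psh
functions $\varphi$ with $\sup\varphi=0$. Let $\theta$ be a K\"ahler form in $P$
and write $\theta+[N]=\rho^*\theta_0+dd^c\varphi_N$ with $\varphi_N\le0$. If
$\psi$ is $\theta$-psh and $\sup\psi=0$, then $\psi+\varphi_N\le\psi$ descends to
a $\theta_0$-psh function on $Y_0$, whose supremum is bounded independently of
$\psi$. Thus, $\sup_\psi\int e^{-\alpha\psi}\rho^*\Omega_0<\infty$.

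We may therefore apply Proposition \ref{p_key}(2), with $1/t$ in place of
$\kappa$ and with $\tau=\alpha c_1/4$. It bounds $\Lambda$ from below by a
positive number which does not depend on $\delta$. This contradicts
\eqref{e_small}.

\medskip

We prove (b). Choose $\delta$ so small that $c_\delta\le1$ and $\Lambda\le1$, and
take $y=1$. By \eqref{e_By}, $K_Y+B_1+2P+\kappa\omega=P+P'$ is nef. Proposition
\ref{p_key}(1) gives
\[
\omega\cdot P^{n-1}\le C'P^n,\qquad C'\coloneqq\frac{5+1/t}{1/t-\kappa}.
\]
By Theorem \ref{t_morse}, $P-\omega/(2nC')$ is big. Hence so is
$Q-\omega/(2nC')$.
\end{proof}

\begin{remark}\label{r_boundary}
In the setting of Theorem \ref{t_comp}, we may assume that $c\ge0$. Take
$Q=P+N$ as in Lemma \ref{l_approx}, with $\delta<1-c$, on a log resolution
$\pi\colon Y\to X$. Set
\[
Z\coloneqq\sum_{E\subset Y}\min\{\ord_EN,\sigma_E(\Gamma)\}E,\qquad
B\coloneqq N-Z-K_{Y/X}.
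\]
Then the coefficients of $B$ are less than one, its negative part is
$\pi$-exceptional, and
\[
\pi^*(K_X+Q)=K_Y+B+P+Z.
\]
Every positive current in $\pi^*\Gamma$ dominates $[Z]$, so
$\ord_EZ\le\sigma_E(\Gamma)$ for every $E$ over $X$. In particular, if $\Gamma$
is K\"ahler, then $Z=0$ and $K_X+Q$ is klt adjoint.
\end{remark}

\section{The MMP for tensor structures}

We first put Theorem \ref{t_comp} in the form needed for the MMP.

\begin{proposition}\label{p_adjoint}
Let $X$ be a klt compact K\"ahler variety, let $K_\F+\Delta$ be
$\mathbb Q$-Cartier and let $s$ and $K_s$ be as in Theorem \ref{t_main}. Let
$\gamma$ be a pseudo-effective class such that $\gamma-K_s$ is K\"ahler.
\begin{enumerate}
\item There are $M>0$ and $\pi\colon Y\to X$, $B$, $P$, $Z$ as in Remark
\ref{r_boundary} such that $M\pi^*\gamma=K_Y+B+P+Z$. Moreover,
$\ord_EZ\le M\sigma_E(\gamma')$ for all $E$ and all pseudo-effective $\gamma'$ in
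a neighbourhood of $\gamma$.
\item If $\gamma$ is nef, then $M\gamma$ is klt adjoint. Moreover, there are
classes $K'$ arbitrarily close to $K_s$ such that $K'+x\gamma$ is klt adjoint for
some $x>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $0<s'<s$ so close to $s$ that $\omega_1\coloneqq\gamma-K_{s'}$ is
K\"ahler. Let $t\coloneqq s'/(1-s')$ and $M\coloneqq1+t$. Then
$MK_{s'}=K_X+t(K_\F+\Delta)$ and
\[
A_X+tA_{\F,\Delta}\ge\Bigl(1-\frac{t(1-s)}s\Bigr)A_X,
\]
where the coefficient on the right is positive. For $t<x\le M$, choose
$0<\kappa<1/t$ with $x(1+\kappa)>M$, and apply Remark \ref{r_boundary} with
$\omega=x\omega_1$. We have
\[
K_X+Q=(M-x)K_{s'}+x\gamma,\qquad
\Gamma=M\gamma+\bigl(x(1+\kappa)-M\bigr)\omega_1.
\]
Thus, $\Gamma$ is big, and $\Gamma-M\gamma'$ is K\"ahler for $\gamma'$ close to
$\gamma$. Taking $x=M$ gives (1). If $\gamma$ is nef, then $\Gamma$ is K\"ahler,
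so $K_X+Q$ is klt adjoint. We obtain (2) by taking first $x=M$, and then $s'$
close to $s$ and $x$ close to $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_main}]
Part (2) follows from Proposition \ref{p_adjoint}(2) and Theorem \ref{t_HX}(2).

\medskip

We prove (1). Let $R$ be a $K_s$-negative exposed ray, so that
$R=\gamma^\perp\cap\NA(X)$ for a nef class $\gamma$. After rescaling $\gamma$,
the class $\gamma-K_s$ is K\"ahler. By Proposition \ref{p_adjoint}(2) and Theorem
\ref{t_HX}(1), for every $\delta>0$ the ray $R$ is spanned by a rational curve $C$
with $-K_s\cdot C\le2n+\delta$. Curves of bounded degree on a compact K\"ahler
variety have finitely many classes, so we may take $\delta=0$.

If $R$ is $(K_s+\omega)$-negative, then $\omega\cdot C<2n$. Hence there are only
finitely many such rays. By Straszewicz's theorem, every extremal ray is a limit
of exposed rays. As $\omega$ is arbitrary, it follows that every $K_s$-negative
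extremal ray is exposed. Since $\NA(X)$ is generated by its extremal rays, (1)
follows.

\medskip

We prove (3). We have just seen that a $K_s$-negative extremal ray is negative
for some klt adjoint class. Theorem \ref{t_HX}(3) gives its contraction and its
flip. Over the base of the contraction, the two classes are positive multiples
of each other, so this is a step of the $K_s$-MMP. By the negativity lemma,
$(1-s)A_X+sA_{\F,\Delta}$ does not decrease.

\medskip

We prove (4). Let $\gamma_\lambda\coloneqq K_s+\lambda\omega$. Call $\lambda\ge1$
\emph{attained} if there is a finite sequence $X\dashrightarrow X'$ of steps of a
$K_s$-MMP with scaling of $\omega$, whose scaling numbers $\lambda_i$ are all at
least $\lambda$, such that the induced class $\gamma'_\lambda$ on $X'$ is nef.
All large numbers are attained. Let $\lambda_*$ be the infimum of the attained
numbers. Then $\gamma_{\lambda_*}$ is pseudo-effective, and we apply Proposition
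\ref{p_adjoint}(1) to it. Fix $\xi>0$ such that, for $|\mu-\lambda_*|\le\xi$, the
class $\gamma_\mu$ lies in the neighbourhood given there and
\[
P_\mu\coloneqq P+M(\mu-\lambda_*)\pi^*\omega
\]
is K\"ahler.

Choose an attained $\lambda<\lambda_*+\xi$, with model $X'$, and set
$\mu\coloneqq\max\{1,\lambda_*-\xi\}\le\lambda$. We claim that $M\gamma'_\mu$ is
klt adjoint. Let $W$ be a common log resolution of $Y$ and of all the models in
the sequence, with $p\colon W\to X'$, and let $K_W+B_W$ be the pull-back of
$K_Y+B$. On $W$ we have
\[
\gamma_y=p^*\gamma'_y+F(y),\qquad
F(y)=\sum_i\Bigl(1-\frac y{\lambda_i}\Bigr)F_i,
\]
where the $p$-exceptional divisor $F_i\ge0$ is the difference between the
pull-backs of $K_s$ before and after the $i$-th step. Since $\gamma'_\lambda$ is
nef, we have $\sigma_E(\gamma_\lambda)=\ord_EF(\lambda)$ for all $E$. Hence the
pull-back $Z_W$ of $Z$ satisfies $Z_W\le MF(\lambda)\le MF(\mu)$. Now
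\[
Mp^*\gamma'_\mu=K_W+\bigl(B_W+Z_W-MF(\mu)\bigr)+P_\mu.
\]
The divisor in brackets is at most $B_W$, so its coefficients are less than one.
Its push-forward to $X'$ is effective, because $X\dashrightarrow X'$ extracts no
divisor. This proves the claim.

The class $\omega'$ is modified K\"ahler. By Theorem \ref{t_HX}(2) and (4), we may
run a $\gamma'_\mu$-MMP with scaling of $\omega'$ which terminates. Each ray that
it contracts is trivial for some $\gamma_y$ with $y>\mu\ge1$ and positive for
$\omega$. It is therefore negative for both $K_s$ and $K_s+\omega$, and this MMP
continues our $K_s$-MMP. If it ends with a Mori fibre space, we are done.
Otherwise $\mu$ is attained, which forces $\mu=\lambda_*=1$, and $K_s+\omega$ is
semi-ample on the last model.

Finally, if $K_s$ is not pseudo-effective, we apply (4) to a class $\omega$ such
that $K_s+\omega$ is not pseudo-effective.
\end{proof}

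\begin{proof}[Proof of Corollary \ref{c_proj}]
In (1), after increasing $\kappa$ slightly, we may assume that $M+\kappa H$ is
ample. By Remark \ref{r_boundary}, there is a log resolution $\pi\colon Y\to X$
such that $\pi^*M-(K_Y+B)$ is ample and $\lceil-B\rceil$ is effective and
exceptional. By Kawamata--Viehweg vanishing,
$\mathcal O_Y(\pi^*M+\lceil-B\rceil)$ has no higher cohomology and no higher
direct images. Its direct image is $\mathcal O_X(M)$, and (1) follows.

In (2), if $(X,\Delta)$ is a klt log Fano pair, we take
$\mathcal L_\F=\det T_X$. Conversely, we apply Proposition \ref{p_adjoint}(1)
with $s=1$ and $\gamma=0$. Then $Z=0$ and $-(K_Y+B)$ is ample. For a small ample
$\mathbb Q$-divisor $H$ on $X$, choose a general effective
$B'\sim_{\mathbb R}-(K_Y+B)-\pi^*H$. Then $\Theta\coloneqq\pi_*(B+B')$ is
effective, $(X,\Theta)$ is klt and $-(K_X+\Theta)\sim_{\mathbb R}H$.
\end{proof}

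\section{Some open problems}\label{s_open}

The generalised pair in Proposition \ref{p_adjoint} depends on the K\"ahler
class $\gamma-K_s$, and we have no control on it as this class tends to zero. For
klt pairs, termination with scaling on K\"ahler varieties holds without any
polarisation \cite{HW26}. This suggests the following.

\begin{question}
In Theorem \ref{t_main}, assume that $s=1$ and that $K_\F+\Delta$ is
pseudo-effective. Does some $(K_\F+\Delta)$-MMP end with a minimal model?
\end{question}

Our proof uses that $X$ is klt in order to start the continuity argument and in
\eqref{e_A}.

\begin{question}
Does Theorem \ref{t_main} hold when $X$ is only log canonical?
\end{question}

\end{document}
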